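\documentclass{amsart}
\usepackage{amssymb,amsthm,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\supp}{\operatorname{supp}}

\title{Shelah groups of all possible cardinalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group $G$ is $n$-Shelah if $X^n=G$ for every $X\subseteq G$ with $|X|=|G|$. Using systolic simplices of groups it is shown that there is a Shelah group of infinite cardinality $\kappa$ if and only if $\kappa\nrightarrow[\kappa]^n_\kappa$ for some $n$. In particular ZFC proves that there is one of cardinality $\aleph_{\omega+1}$, and it is consistent that there is one of cardinality $\aleph_\omega$. The same construction strengthens Corson's theorem on J\'onsson groups. It is also shown that under GCH the least $n$ for which an infinite $n$-Shelah group exists is $6$.
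\end{abstract}

\maketitle

\section{Introduction}

A group, or an algebra with countably many finitary operations, is \emph{J\'onsson} if it has no proper subalgebra of its own cardinality. A group $G$ is \emph{$n$-Shelah} if for each $X\subseteq G$ with $|X|=|G|$ every element of $G$ is a product of exactly $n$ elements of $X$. It is \emph{Shelah} if this holds for some exponent $n$. Shelah \cite{Sh} built a J\'onsson group of cardinality $\aleph_1$, and a $6640$-Shelah group of cardinality $\lambda^+$ whenever $2^\lambda=\lambda^+$. Banakh \cite{Ban} lowered the exponent to $36$.

Corson \cite{Cor} proved that an uncountable cardinal carries a simple torsion-free J\'onsson group exactly when it carries a J\'onsson algebra. His argument does not bound the number of steps in which a large set generates. Bounds depending on the set were obtained at $\aleph_1$ by Corson, Olshanskii and Varghese \cite{COV}. Po\'or and Rinot \cite{PR} then constructed $10120$-Shelah groups at all successors of regular cardinals, and Shelah groups at the regular $\kappa$ satisfying $\square(\kappa)$. They use a strong colouring together with a subadditive unbounded map. We show that the colouring alone suffices, in any finite dimension and at any cardinal.

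Recall that $\kappa\nrightarrow[\kappa]^n_\kappa$ means that some map $[\kappa]^n\to\kappa$ is onto when restricted to $[Y]^n$, for every $Y\subseteq\kappa$ of cardinality $\kappa$. Our main result is as follows.

\begin{theorem}\label{main}
Let $\kappa$ be an uncountable cardinal and $A$ a torsion-free group with $|A|<\kappa$.
\begin{enumerate}
\item There is a J\'onsson algebra of cardinality $\kappa$ if and only if $A$ embeds in a simple torsion-free group of cardinality $\kappa$ with no proper subsemigroup of cardinality $\kappa$.
\item The following are equivalent:
\begin{enumerate}[(a)]
\item $\kappa\nrightarrow[\kappa]^n_\kappa$ for some positive integer $n$;
\item there is a Shelah group of cardinality $\kappa$;
\item $A$ embeds in a simple torsion-free Shelah group of cardinality $\kappa$.
\end{enumerate}
The exponent in (c) can be taken to depend only on the $n$ in (a).
\end{enumerate}
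\end{theorem}

Part (1) contains Corson's theorem, and its proof does not use Obraztsov's embedding theorem. In part (2) the implication (b)$\Rightarrow$(a) is easy (compare \cite{PR}). It also holds for $\kappa=\aleph_0$, where (a) fails by Ramsey's theorem. Known partition relations, all surveyed in \cite{Rin}, now give many examples.

\begin{corollary}
There is an absolute constant $n$ such that an $n$-Shelah group of cardinality $\kappa$ exists when
\begin{enumerate}
\item $\kappa$ is regular, uncountable, and has a nonreflecting stationary subset;
\item $\kappa=\lambda^+$, with $\lambda$ singular and not a limit of weakly inaccessible cardinals; or
\item $\kappa$ is regular, uncountable, and there is a $\kappa$-Souslin tree.
\end{enumerate}
\end{corollary}

Thus there is a Shelah group of cardinality $\aleph_{\omega+1}$ in ZFC. Rinot asks whether every successor of a singular cardinal which carries a J\'onsson algebra carries a Shelah group \cite[Problem 12]{Rin}. Theorem \ref{main} turns this into a question about partition relations alone, which we do not settle in general. Singular cardinals are also covered by the theorem.

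\begin{corollary}\label{singular}
No Shelah group has singular strong limit cardinality. If ZFC is consistent, then so is the existence of a Shelah group of cardinality $\aleph_\omega$.
\end{corollary}

The exponent in Theorem \ref{main} is large and we do not compute it. Banakh asked on MathOverflow how small the exponent of an infinite Shelah group can be, and values up to $3$ were excluded there by Protasov and Cornulier. A separate argument gives the following.

\begin{theorem}\label{six}
If $\lambda$ is uncountable and $2^\lambda=\lambda^+$, then there is a torsion-free $6$-Shelah group of cardinality $\lambda^+$. No group of infinite regular cardinality is $5$-Shelah.
\end{theorem}

An $n$-Shelah group is $(n+1)$-Shelah. So, by Corollary \ref{singular}, under GCH the least exponent is exactly $6$. We do not know whether ZFC alone provides an infinite $6$-Shelah group.

Small cancellation over malnormal subgroups is Shelah's method, and steering it by a colouring is the idea of Po\'or and Rinot. To prove Theorem \ref{main} we replace their chains of amalgams by a system of groups indexed by finite sets of ordinals. Each group is a small cancellation quotient of the direct limit of the smaller ones.

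\section{The geometric lemmas}

Simplicial complexes will be finite dimensional, but not necessarily locally finite. Paths and distances are taken in the $1$-skeleton. A complex is \emph{$k$-large} if it is flag and every cycle of length at least $4$ and less than $k$ has a diagonal. This property passes to full subcomplexes. We use the following results of Januszkiewicz and \'Swi\k{a}tkowski \cite[Corollaries 1.5 and 17.4, Theorems 2.1 and 4.1]{JS}.

\begin{proposition}\label{systolic}
Let $k\ge7$. A simplex of groups whose local developments have $k$-large links is developable. Its development with respect to the direct limit is a simply connected simplicial complex with $k$-large links. Any such complex is $k$-large and contractible, and its $1$-skeleton is hyperbolic with an absolute constant.
\end{proposition}

Fix an integer $\delta\ge1$ such that, in all of these complexes, two geodesics with a common origin stay $\delta$-close at equal times up to the Gromov product of their ends. Fix $\ell\ge3\delta$ so large that a path whose subpaths of length at most $\ell/6$ are $(2,1)$-quasigeodesics is a quasigeodesic. We take $\ell$ divisible by $6$ and put $k=3\ell+3\delta+5$.

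In all our actions the vertices have \emph{types}, which the group preserves, and adjacent vertices have different types.

\begin{definition}
An action is \emph{tight} if the following hold for every $h\ne1$.
\begin{enumerate}[(T1)]
\item Any two distinct vertices fixed by $h$ are adjacent.
\item Let $P$ be a path of length at most $\ell$ from a vertex $w$ to $hw$. If each vertex of $P$ has the type of some vertex fixed by $h$, then $P$ contains a vertex fixed by $h$.
\end{enumerate}
\end{definition}

Tightness passes to the full subcomplex spanned by any set of types. By (T1), vertex stabilizers in a tight action are malnormal.

\begin{lemma}\label{chord}
Let $\Sigma$ be simply connected with $k$-large links. Let $\tau,\tau'$ be geodesics of length $d\ge1$ from a vertex $p$. Suppose their ends are joined by a path of length at most $\ell$ whose vertices are at distance at least $d$ from $p$. Then $\tau_{d-1}$ and $\tau'_{d-1}$ are equal or adjacent.
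\end{lemma}

\begin{proof}
Suppose not. Put $i=d-1$ and call $d(p,v)$ the height of $v$. The vertices $\tau_i,\tau'_i$ are joined by a path of length at most $\ell+2$ whose interior has height greater than $i$. They are also joined by a path of length at most $2(\ell+\delta+1)+\delta$ whose interior has height less than $i$: descend $\ell+\delta+1$ steps, or as far as $p$, cross by a geodesic of length at most $\delta$, and ascend. Shorten each path along its diagonals until it has none. No edge joins the two interiors. So we have a cycle without diagonals, of length at least $4$ and less than $k$, a contradiction.
\end{proof}

\begin{lemma}\label{localglobal}
Let $\Gamma$ act on a simply connected complex $\Sigma$ with $k$-large links. Suppose that each vertex stabilizer is torsion-free and acts tightly on the link of its vertex. Then $\Gamma$ is torsion-free, and the action is tight and acylindrical with absolute constants.
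\end{lemma}

\begin{proof}
An element of prime order cannot act freely on a finite dimensional contractible complex. It would therefore fix a vertex, so $\Gamma$ is torsion-free.

Suppose $h\ne1$ fixes the ends of a geodesic $\tau$ of length $d\ge2$. Apply Lemma \ref{chord} to $\tau$ and $h\tau$. As $\tau_{d-1}$ and $h\tau_{d-1}$ have the same type, they are equal. Likewise $h$ fixes $\tau_{d-2}$. This contradicts (T1) in the link of $\tau_{d-1}$, and so (T1) holds in $\Sigma$.

Suppose $P$ violates (T2), and let $p$ be a vertex fixed by $h$. Replacing $P$ by a subpath of the concatenation of $P$ and $hP$, we may assume that $w$ is a vertex of $P$ nearest to $p$. By Lemma \ref{chord}, the penultimate vertex $v$ of a geodesic from $p$ to $w$ is fixed by $h$. It is adjacent to both $w$ and $hw$. Shorten $P$ until it has no diagonals. By $k$-largeness $v$ is then adjacent to every vertex of $P$. By (T1), the fixed vertices having the types of the vertices of $P$ also lie in the link of $v$. This contradicts (T2) in that link.

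For acylindricity we use a pigeonhole argument in the spirit of Rips and Sela \cite{RS}. Let $\varepsilon$ be a positive integer and $\sigma$ a geodesic from $p$ to $q$. Suppose $2\varepsilon+2$ distinct elements $h$ move both $p$ and $q$ by at most $\varepsilon$. Each function $i\mapsto d(p,h\sigma_i)-i$ is nonincreasing, with integer values in $[-\varepsilon,\varepsilon]$. Given $W$, if $\sigma$ is long enough in terms of $\varepsilon$ and $W$, all these functions are constant on an interval $I$ of length $W$. Two elements $h\ne h'$ give the same constant. Thus $h\sigma|_I$ and $h'\sigma|_I$ are terminal segments of two geodesics of equal length from $p$.

By hyperbolicity $d(h\sigma_i,h'\sigma_i)$ is bounded in terms of $\varepsilon$. Hence, if $W$ is large in terms of $\varepsilon$, it is at most $\delta$ on the first half of $I$. For $j$ near the start of $I$, join $h\sigma_j$ to $h'\sigma_j$ by ascending $\delta$ steps, crossing, and descending. Lemma \ref{chord} gives $h\sigma_{j-1}=h'\sigma_{j-1}$. Doing this for three consecutive $j$ contradicts (T1) for $h^{-1}h'$.
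\end{proof}

For the rest of this section $\Gamma$ and $\Sigma$ are as in Lemma \ref{localglobal}. Let $\Delta$ be a simplex with a vertex of every type, $o$ a vertex of $\Delta$, and $H$ the pointwise stabilizer of $\Delta$. If $1\ne h\in H$, then $h$ fixes only the vertices of $\Delta$, and
\begin{equation}\label{separation}
\text{every path of length at most $\ell$ from a vertex $w$ to $hw$ meets $\Delta$.}
\end{equation}

We recall some standard consequences of acylindricity for a torsion-free group (see \cite{Bow} and \cite[Section 6]{DGO}). Every loxodromic element $a$ has stable translation length $\|a\|\ge\eta$, for an absolute $\eta>0$. It lies in a unique maximal cyclic subgroup, which contains the centralizer of each nontrivial power of $a$. Call two loxodromic elements \emph{independent} if these cyclic subgroups differ, in which case they meet trivially. If $d(p,ap)\le D$, then the broken line through $\langle a\rangle p$ is a quasigeodesic and $d(p,a^jp)=|j|\,\|a\|+O(1)$, with constants depending only on $D$. Two such lines belonging to independent elements can stay $C$-close only for a distance bounded in terms of $C$ and $D$.

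\begin{lemma}\label{loxodromic}
Suppose $y_0,\dots,y_q\in\Gamma$ have no common fixed vertex in $\Delta$, and let $z_1,\dots,z_m\in H\setminus\{1\}$. There is a product $u$ of $y_0,\dots,y_q$, each used once, and at most $q+m+1$ copies of $z_1$, such that $u,uz_1,\dots,uz_m$ are all loxodromic.
\end{lemma}

\begin{proof}
Let $x,y\in\Gamma$. The simplex $x^{-1}\Delta$ cannot contain both a vertex $w\in y\Delta\setminus\Delta$ and a vertex $w'\in z_1y\Delta\setminus\Delta$, since the path $w,w',z_1w$ would violate \eqref{separation}. So $x^{-1}\Delta\cap z_1^ey\Delta\subseteq\Delta$ for some $e\in\{0,1\}$. By considering types, a vertex of $\Delta$ fixed by $xz_1^ey$ is then fixed by both $x$ and $y$. Inductively we obtain $x=y_0z_1^{e_1}y_1\cdots z_1^{e_q}y_q$ fixing no vertex of $\Delta$, that is, with $x\Delta\cap\Delta=\emptyset$.

Let $\sigma$ be a shortest path from $\Delta$ to $x\Delta$, of length $d\ge1$. Call $h\in H$ \emph{exceptional} if $x^{-1}\sigma_{d-1}$ and $h\sigma_1$ are joined by a path of length at most $\ell/2$ avoiding $\Delta$. By \eqref{separation} at most one element is exceptional.

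We claim that $a=xh$ is loxodromic when $h$ is not exceptional. Put $\Lambda_{id}=a^i\Delta$, and $\Lambda_{id+j}=\{a^i\sigma_j\}$ for $0<j<d$. We show by induction on $t-s$ that
\[
d(\Lambda_s,\Lambda_t)\ge t-s\qquad\text{for }0\le t-s\le\ell/6 .
\]
If no multiple of $d$ lies strictly between $s$ and $t$, this follows from the choice of $\sigma$. Otherwise translate so that $s<0<t$, and let $\rho$ be a shortest path from $\Lambda_s$ to $\Lambda_t$. Suppose it has length less than $t-s$. Go from $a^{-1}\sigma_{d-1}$ through $\Lambda_{-1},\dots,\Lambda_s$, along $\rho$, and through $\Lambda_t,\dots,\Lambda_1$ to $\sigma_1$. This can be done in at most $3(t-s)\le\ell/2$ steps. Applying $h$, which is not exceptional, we see that the path meets $\Delta$. By induction the sets $\Lambda_r$ just listed miss $\Delta$, so $\rho$ meets $\Delta$. By induction again $\rho$ has length at least $-s+t$, a contradiction.

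Join the paths $a^i\sigma$ by at most one edge in each $a^i\Delta$. The result is invariant under $a$, and it is a quasigeodesic by the choice of $\ell$. This proves the claim.

Finally, $z_1$ has infinite order. So for some $0\le e\le m+1$ none of $z_1^e,z_1^ez_1,\dots,z_1^ez_m$ is exceptional. Take $u=xz_1^e$.
\end{proof}

The next statement collects results of Dahmani, Guirardel and Osin \cite{DGO}. They are the construction of a very rotating family from a small cancellation family (Section 6.2), the two qualitative Greendlinger lemmas (Section 5.1), and the lifting of elliptic isometries (Section 5.2).

\begin{proposition}\label{rotating}
There is an absolute $\theta>0$ such that for every $R$ there are $T_0,\varepsilon>0$ with the following property. Let a group $\Gamma$ act on a $\delta'$-hyperbolic graph $X$, where $\delta'\ge1$. Let $\mathcal R$ be a conjugation invariant family of subgroups, with equivariantly assigned $10\delta'$-strongly quasiconvex sets $Q_P$, $P\in\mathcal R$. Suppose that, for some $T\ge T_0\delta'$, nontrivial elements of members of $\mathcal R$ move every point by at least $T$, and the $20\delta'$-neighbourhoods of $Q_P$ and $Q_{P'}$ meet in a set of diameter at most $\varepsilon T$ for $P\ne P'$.

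Then there is an equivariant $1$-Lipschitz map from $X$ to a $\theta$-hyperbolic geodesic $\Gamma$-space $\dot X$. This space contains an apex for each $P\in\mathcal R$, whose stabilizer is the normalizer of $P$. The apices are at distance at least $R$ from each other and from the image of $X$. For the subgroup $N$ generated by $\mathcal R$:
\begin{enumerate}[(i)]
\item every nontrivial element of $N$ which is elliptic on $\dot X$ lies in a member of $\mathcal R$;
\item if $1\ne\nu\in N$ and $x$ is in the image of $X$, then any geodesic $[x,\nu x]$ passes through the apex $\xi$ of some $P$, and contains points $q_1,q_2$ on opposite sides of $\xi$ with $25\theta\le d(\xi,q_i)\le30\theta$ and $d(q_1,\rho q_2)\le5\theta$ for some $\rho\in P$;
\item every element of $\Gamma/N$ which is elliptic on $\dot X/N$ has a preimage which is elliptic on $\dot X$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{quotient}
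For all positive integers $m,D$ there is $L=L(m,D)$ with the following property. Let $f$ be a partial function from $(H\setminus\{1\})^m$ to $H$ which is equivariant under conjugation by $H$. Then there is a normal subgroup $N$ of $\Gamma$ such that
\begin{enumerate}
\item $\Gamma/N$ is torsion-free, and nontrivial elements of $N$ move every vertex by at least $k$;
\item $\Sigma/N$ is a $k$-large simplicial complex on which $\Gamma/N$ acts tightly;
\item if $f(\bar z)$ is defined, $d(o,uo)\le D$, and $u,uz_1,\dots,uz_m$ are loxodromic, then $f(\bar z)$ is congruent modulo $N$ to a positive word of length at most $L$ in $u,z_1,\dots,z_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $R$ much larger than $k$ and $\theta$, and let $T_0,\varepsilon$ be as in Proposition \ref{rotating}. We choose in turn a large integer $J_0$, distinct primes $p_1,\dots,p_{J_0+1}$ in an interval $[Q,2Q]$ with $Q>D/\eta$, and a large integer $M$. These will depend only on $m$ and $D$.

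\emph{The relators.} Given $(u,\bar z)$ as in (3), put $g=f(\bar z)$, $a_{2i-1}=u$ and $a_{2i}=uz_i$, reading the index of $z$ modulo $m$. Consecutive $a_j$ are independent, since otherwise the nontrivial elliptic element $z_i$ would lie in a loxodromic cyclic group. So there is a least $J\in\{J_0,J_0+1\}$ for which $a_J$ and $g^{-1}a_1g$ are independent. Set
\[
r=r(u,\bar z)=a_1^{Mp_1}a_2^{Mp_2}\cdots a_J^{Mp_J}g^{-1},
\]
and let $N$ be the normal closure of all these elements. Then (3) holds.

Let $\lambda_r$ be the $r$-invariant broken line through the images of $o$ under the prefixes of the bi-infinite word $\cdots rrr\cdots$. Since $g$ fixes $o$, it is a concatenation of \emph{syllables}, one for each factor $a_j^{Mp_j}$. The ends of a syllable are between $\eta MQ$ and $2DMQ$ apart. Consecutive syllables belong to independent elements. Hence, for large $M$, the line $\lambda_r$ is a quasigeodesic with constants depending only on $D$, and $\|r\|\ge c_DJ_0MQ$ with $c_D>0$ depending only on $D$. Choose $\delta'$, depending only on $D$, so that the graph is $\delta'$-hyperbolic and a neighbourhood of $\lambda_r$, of radius depending only on $D$, is $10\delta'$-strongly quasiconvex. Below, implied constants depend only on $D$.

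\emph{Small cancellation.} Let $r'=r(u',\bar z')$ and $h\in\Gamma$. Suppose $\lambda_r$ and $h\lambda_{r'}$ are $O(1)$-close along $4m+10$ syllables of $\lambda_r$. Inside this overlap, every breakpoint of either line is $O(1)$-close to a breakpoint of the other. Otherwise two consecutive syllables would both run for a long distance along a single syllable, contrary to independence. So, apart from those at the ends of the overlap, the syllables of the two lines are matched in pairs.

Let a syllable of index $j$ start at the prefix $\pi_j$. Let it be matched with one of index $j'$ starting at $\pi'_{j'}$, where $\pi'_{j'}$ includes the factor $h$. The elements $b=\pi_ja_j\pi_j^{-1}$ and $b'=\pi'_{j'}a'_{j'}\pi_{j'}'^{-1}$ are not independent. Thus $b=\rho^e$ and $b'=\rho^{e'}$ for some $\rho$, with $0<e,|e'|\le D/\eta$. Comparing lengths gives $M(p_je-p_{j'}|e'|)=O(1)$. For large $M$ this forces $p_je=p_{j'}|e'|$, so $j=j'$ and $e=|e'|$. As matched syllables have equal indices, the two lines run in the same direction. Hence $b=b'$.

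Take $2m$ consecutive matched syllables within one period of $\lambda_r$. For these, $t=\pi_j^{-1}\pi'_j$ satisfies $a_j=ta'_jt^{-1}$. It does not depend on $j$, because $\pi_{j+1}^{-1}\pi'_{j+1}=a_j^{-Mp_j}t\,a_j'^{Mp_j}=t$. Therefore $t$ conjugates $(u',\bar z')$ to $(u,\bar z)$. It maps the fixed set $\Delta$ of $z'_1$ to the fixed set $\Delta$ of $z_1$, so $t\in H$. Equivariance of $f$ gives $tr't^{-1}=r$. The equation $\pi'_j=\pi_jt$ now gives $h\in\langle r\rangle t\langle r'\rangle$, whence $hr'h^{-1}=r$. If $(u',\bar z')=(u,\bar z)$, then $t$ centralizes two independent elements, so $t=1$ and $h\in\langle r\rangle$. In particular $\langle r\rangle$ is its own normalizer.

Let $\mathcal R$ consist of the conjugates of the groups $\langle r\rangle$. Choose one relator for each conjugacy class, and assign to its conjugates the corresponding translates of our neighbourhood of $\lambda_r$. Overlaps for distinct members of $\mathcal R$ have diameter $O(mMQ)$, while translation lengths are at least $c_DJ_0MQ$. So for large $J_0$, and then large $M$, Proposition \ref{rotating} applies.

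\emph{Proof of (1).} By (ii), nontrivial elements of $N$ move vertices by at least $2R\ge k$. An element of finite order in $\Gamma/N$ has an elliptic preimage $x$, by (iii). If $x\ne1$, a nontrivial power of $x$ lies in $N$, hence in some $P\in\mathcal R$ by (i). Then $x$ centralizes the cyclic group $P$, so $x\in P\le N$.

\emph{Proof of (2).} By (1), closed paths of length less than $k$ in $\Sigma/N$ lift to closed paths. It follows that $\Sigma/N$ is simplicial and $k$-large. Tightness will follow from this claim.
\begin{quote}
If $h\ne1$ fixes a vertex $v$, and $w,w'$ are vertices with $d(w,w')\le\ell$ and $w'\in Nhw$, then $\nu w'=h\nu w$ for some $\nu\in N$.
\end{quote}
Work in $\dot X$. Translate the pair $(w,w')$ by $N$ so that $d(v,w)$ is within $\theta$ of $d(v,Nw)$. Suppose $w'\ne hw$, and apply (ii) to $[w',hw]$. The apex $\xi$ is far from $[w,w']$. So each $q_i$ is $2\theta$-close to $[v,w]$ or to $h[v,w]$.

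If both are close to the same segment, then a conjugate of $\rho^{\pm1}$ brings $w$ closer to $v$ by at least $46\theta-9\theta$, which is impossible. Otherwise $\xi$ is $32\theta$-close to both segments, and so $d(\xi,h\xi)\le128\theta<R$. Then $h$ fixes $\xi$. It therefore lies in a member of $\mathcal R$ and is loxodromic on $\Sigma$, a contradiction. The claim is proved.

Now let $\bar h\ne1$ in $\Gamma/N$ fix a vertex, and lift it to an element $h$ fixing a vertex of $\Sigma$. The claim with $w=w'$ shows that the vertices fixed by $\bar h$ are the images of those fixed by $h$. This gives (T1). It also shows that a path of length at most $\ell$ from $\bar w$ to $\bar h\bar w$ lifts to a path from some $w$ to $hw$. This gives (T2).
\end{proof}

\section{The proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The backward implication in (1) and the implication (c)$\Rightarrow$(b) are trivial.

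For (b)$\Rightarrow$(a), let $G$ be $n$-Shelah with underlying set $\kappa$, and suppose that $\kappa\nrightarrow[\kappa]^n_\kappa$ fails. Let $f_1,\dots,f_q:[\kappa]^n\to G$ list the ways of forming a product of $n$ factors from an $n$-element set. Start with $X_0=B_0=\kappa$. Given $X_{i-1}$ and $B_{i-1}$ of cardinality $\kappa$, split $B_{i-1}$ into $\kappa$ pieces of cardinality $\kappa$. There is $X_i\subseteq X_{i-1}$ of cardinality $\kappa$ such that $f_i$ on $[X_i]^n$ omits one of the pieces, which we call $B_i$. Then $X_q^n$ misses $B_q$, a contradiction.

The two remaining implications are proved together. Let $n$ be as in (a), or let $n=\omega$ if we only have a J\'onsson algebra. Call a set \emph{small} if it is finite, nonempty and of size at most $n$. In either case there is a map from the small subsets of $\kappa$ to $\kappa$ which is onto when restricted to the small subsets of any set of cardinality $\kappa$. (For $n=\omega$ this is the usual combinatorial form of a J\'onsson algebra; see \cite[Section 8]{Kan}.) Call such a map \emph{strong}. Its domain and range may be transported along bijections.

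\emph{Closed sets.} Take a strong map $\psi$ whose values are the finite subsets of $\kappa$, and put $c(s)=\psi(s)\cap\min s$. Call $E\subseteq\kappa$ \emph{closed} if $c(s)\subseteq E$ for all small $s\subseteq E$.

The closure $\cl(U)$ of a finite set $U$ is finite. Indeed, start with $\gamma_0=\max U$. Let $\gamma_{i+1}$ be the largest ordinal below $\gamma_i$ lying in $U$ or in some $c(s)$ with $s\subseteq\{\gamma_0,\dots,\gamma_i\}$, if there is one. This sequence terminates and lists a closed set containing $U$.

From now on closed sets are finite. Write $E-\gamma$ for $E\setminus\{\gamma\}$, and put
\[
\ex(E)=\{\gamma\in E: E-\gamma\text{ is closed}\},\qquad E^\circ=E\setminus\ex(E).
\]
Removing any subset of $\ex(E)$ leaves a closed set. If $F\subsetneq E$ are closed, then $\max(E\setminus F)\in\ex(E)$. Consequently $\ex(E)=\{\gamma\}$ if and only if $E=\cl\{\gamma\}$.

Let $W$ be the set of words in the elements of $A$ and letters $t_\gamma^{\pm1}$, $\gamma<\kappa$. A word is \emph{over $E$} if it involves $t_\gamma$ only for $\gamma\in E$. Fix a well-ordering of $W$ and a strong map $\varphi$ from the small subsets of $W$ to $W$.

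\emph{The groups.} By recursion on $|E|$ we define torsion-free groups $G_E$, generated by $A$ and the $t_\gamma$ with $\gamma\in E$. They come with compatible inclusions $G_F\le G_E$ for closed $F\subseteq E$, and satisfy:
\begin{enumerate}[(I)]
\item $G_F\cap G_{F'}=G_{F\cap F'}$ for closed $F,F'\subseteq E$;
\item the nerve $\Sigma_E$ of the cosets $xG_{E-\gamma}$, for $x\in G_E$ and $\gamma\in\ex(E)$, is $k$-large, and $G_E$ acts tightly on it. Here $xG_{E-\gamma}$ has type $\gamma$.
\end{enumerate}
Let $G_\emptyset=A$. If $\ex(E)=\{\gamma\}$, let $G_E=G_{E-\gamma}*\langle t_\gamma\rangle$. Then $\Sigma_E$ is discrete, and (II) says that a free factor is malnormal.

Suppose $|\ex(E)|\ge2$. On the simplex $\Delta$ with vertex set $\ex(E)$, assign the group $G_{E\setminus S}$ to each nonempty face $S$. By (I), the link of $S$ in the local development is the full subcomplex of $\Sigma_{E\setminus S}$ on the types in $\ex(E)\setminus S$. By (II) it is $k$-large, and $G_{E\setminus S}$ acts tightly on it. So Proposition \ref{systolic} and Lemma \ref{localglobal} apply to the direct limit $\Gamma$ and the development $\Sigma$. The pointwise stabilizer of $\Delta$ is $H=G_{E^\circ}$.

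Put $n_E=\min(n,|E|)$, $m=n_E+2$ and $D=2n_E+2$. We define a partial function $f_E$ on $(H\setminus\{1\})^m$. Suppose $z_1$ and $z_2$ have trivial common centralizer in $H$. Let $(w_1,w_2)$ be the lexicographically least pair of words over $E^\circ$ representing $(t^{-1}z_1t,t^{-1}z_2t)$ for some $t\in H$. This $t$ is unique. For $j\ge3$ let $w_j$ be the least word over $E^\circ$ representing $t^{-1}z_jt$. If $\varphi(\{w_3,\dots,w_m\})$ is a word over $E^\circ$, put
\[
f_E(\bar z)=t\,\varphi(\{w_3,\dots,w_m\})\,t^{-1}.
\]
This function is equivariant. Let $N$ be given by Lemma \ref{quotient}, and set $G_E=\Gamma/N$.

By parts (1) and (2) of that lemma, $G_E$ is torsion-free, $G_{E\setminus S}$ embeds in it as the stabilizer of the face $S$, and $\Sigma_E=\Sigma/N$ satisfies (II). In particular $G_{E-\gamma}\cap G_{E-\gamma'}=G_{E\setminus\{\gamma,\gamma'\}}$. Every proper closed subset of $E$ lies in some $E-\gamma$ with $\gamma\in\ex(E)$, so (I) follows by induction.

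Let $G$ be the directed union of the $G_E$. It is torsion-free and contains $A$. By (I), each $x\in G$ has a least closed set $\supp(x)$ with $x\in G_{\supp(x)}$. The $t_\gamma$ have distinct supports, so $|G|=\kappa$. Each $G_E$ has cardinality at most $|A|+\aleph_0<\kappa$, and it is malnormal in $G$ by (T1) and the transitivity of malnormality.

\emph{Large sets generate.} Let $X\subseteq G\setminus\{1\}$ have cardinality $\kappa$, and let $g\in G$. Choose $z_1\in X$ and $z_2\in X\setminus G_{\supp(z_1)}$. By malnormality they have trivial common centralizer in $G$. Let $(w_1,w_2)$ be the least pair in $W$ representing $(t^{-1}z_1t,t^{-1}z_2t)$ for some $t\in G$.

The least words representing elements of $t^{-1}Xt$ form a set of cardinality $\kappa$. So there are $z_3,\dots,z_{j+2}\in X$, with $1\le j\le n$, such that the least words $w_i$ for $t^{-1}z_it$ satisfy
\[
\varphi(\{w_3,\dots,w_{j+2}\})=w,\qquad\text{where $w$ is a word for }t^{-1}gt.
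\]
As $X$ realizes $\kappa$ different supports, it has an infinite subset $X'$ whose elements have distinct supports of one size $j'$. Choose a finite $U\subseteq\kappa$ with $|U|>\max(j,j')$ which includes the indices of all letters in $w,w_1,\dots,w_{j+2}$ and in a word for $t$.

The union of the supports of elements of $X$ has cardinality $\kappa$. It therefore has a small subset $s$ with $\min s>\max U$ and $\psi(s)=U$, so that $c(s)=U$. Choose $y_1,\dots,y_q\in X$, with $q\le|s|$, whose supports cover $s$. Let $E_0$ be the closure of the union of these supports. Choose $y_0\in X'$ with $\supp(y_0)\not\subseteq E_0$, and put $E=\cl(E_0\cup\supp(y_0))$.

No $\supp(y_i)$ equals $E$. For $i\ge1$ this holds because $E\ne E_0$, and for $i=0$ because $|E|>j'$. Hence each $y_i$ lies in some $G_{E-\gamma}$ with $\gamma\in\ex(E)$. No single $\gamma$ serves for all $i$, as the supports generate $E$. Thus $|\ex(E)|\ge2$. In the group $\Gamma$ used to build $G_E$, each $y_i$ fixes a vertex of $\Delta$, and they have no common fixed vertex in $\Delta$.

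Since $U=c(s)$ and $s\subseteq E$, we have $U\subseteq E^\circ$. Also $j,q\le n_E$. Extend $(z_1,\dots,z_{j+2})$ to an $m$-tuple $\bar z$ by repeating $z_3$. By the choice of $U$ this tuple lies in $H$, the words used to define $f_E(\bar z)$ are the $w_i$ above, and $f_E(\bar z)=g$.

Let $u$ be given by Lemma \ref{loxodromic}. Each $y_i$ moves $o$ by at most $2$ and $z_1$ fixes $o$, so $d(o,uo)\le2q+2\le D$. By Lemma \ref{quotient}(3), $g$ is a product of at most $(2q+m+2)L(m,D)$ elements of $X$.

Thus $G$ has no proper subsemigroup of cardinality $\kappa$. By malnormality every nontrivial conjugacy class has cardinality $\kappa$, so $G$ is simple. This proves (1).

\emph{The exact exponent.} If $n$ is finite, we have found $B$, depending only on $n$, with $G=\bigcup_{i=1}^BX^i$ for every $X$ of cardinality $\kappa$. The set $I=\{i\ge1:1\in X^i\}$ is closed under addition. Let $d$ be the greatest common divisor of $I\cap[1,3B]$. Two products of at most $2B$ elements of $X$ with the same value have lengths congruent modulo $d$, as one sees by appending a product representing the inverse. So length modulo $d$ defines a homomorphism of $G$ onto $\mathbb Z/d$. Simplicity gives $d=1$. Then $I$ contains every integer from $9B^2$ on, and $X^{9B^2+B}=G$.
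\end{proof}

\begin{proof}[Proof of Corollary \ref{singular}]
Let $\kappa$ be a singular strong limit. By the canonization lemma \cite{EHMR}, any colouring of $[\kappa]^n$ with $\operatorname{cf}(\kappa)^+$ colours takes at most $\operatorname{cf}(\kappa)$ values on some set of cardinality $\kappa$. So (a) of Theorem \ref{main} fails.

For the second statement assume GCH, and let $\kappa=\aleph_\omega$. Let $\mathbb P_j$ consist of the partial functions $[\kappa]^2\to\omega_j$ of size less than $\omega_j$. The Easton product $\prod_{j<\omega}\mathbb P_j$ preserves cardinals and adds colourings $c_j:[\kappa]^2\to\omega_j$.

We check that $c_j$ takes every value on every set of cardinality $\kappa$. Force first with $\prod_{i>j}\mathbb P_i$, which adds no $\omega_j$-sequences. Given a name for such a set and a condition in $\prod_{i\le j}\mathbb P_i$, take $\omega_{j+1}$ extensions $p_\xi$ forcing distinct ordinals $\alpha_\xi$ into the set. By the $\Delta$-system lemma there are two compatible $p_\xi,p_\zeta$ whose union leaves $\{\alpha_\xi,\alpha_\zeta\}$ uncoloured. We may give that pair any colour.

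Now colour $\alpha<\beta<\gamma<\zeta$ by $c_j(\gamma,\zeta)$, where $j=c_0(\alpha,\beta)$. This witnesses $\kappa\nrightarrow[\kappa]^4_\kappa$, and Theorem \ref{main} applies.
\end{proof}

\section{The least exponent}

Suppose a group is the union of a continuous chain of malnormal subgroups $G_\alpha$ with $G_0=1$. The \emph{level} of $x\ne1$ is the $\alpha$ with $x\in G_{\alpha+1}\setminus G_\alpha$, and the identity has level $-1$. For $x\notin G_\alpha$ and $a,b,a',b'\in G_\alpha$, malnormality gives:
\begin{enumerate}[(M1)]
\item $axb=a'xb'$ implies $a=a'$ and $b=b'$;
\item no nontrivial power of $x$ lies in $G_\alpha$;
\item $xax\in G_\alpha$ implies $(xa)^2=1$, which is impossible in a torsion-free group.
\end{enumerate}

\begin{lemma}\label{hexagon}
Let $H$ be a subgroup of torsion-free groups $K$ and $L$ which is malnormal in $L$. Let $x\in L\setminus H$ and $y_1,y_2,y_3\in K\setminus H$. Assume that, for $h\in H$ and signs $e,e'$, none of the following elements lies in $H$:
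\begin{enumerate}[(i)]
\item $y_i^ehy_j^{e'}$, unless $i=j$, $e'=-e$ and $h=1$;
\item $y_i^ey_j^{-e}hy_l^{e'}$ with $i\ne j$;
\item $y_i^ey_j^{-e}y_l^ey_m^{-e}$ with $i\ne j$, $j\ne l$ and $l\ne m$.
\end{enumerate}
Then $M=(K*_HL)/\langle\!\langle xy_1xy_2xy_3\rangle\!\rangle$ is torsion-free, $K$ and $L$ embed in $M$ with intersection $H$, and $K$ is malnormal in $M$.
\end{lemma}

\begin{proof}
To the graph of groups for $K*_HL$ add a loop $s$ at $K$ and two Euclidean triangles, all with trivial groups. The first triangle imposes $s=x$. It has base $s$, angle $2\pi/3$ at $L$, and angles $\pi/6$ at $K$. The second is equilateral and imposes $sy_1sy_2sy_3=1$. This complex of groups has fundamental group $M$.

The link at $L$ has vertex set $L/H$, with an edge of length $2\pi/3$ from $aH$ to $axH$ for each $a\in L$. A cycle with at most two edges would give $x\in H$, or $x^{-1}hx\in H$ with $1\ne h\in H$, or $xhx\in H$ with $h\in H$. All three are impossible.

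The link at $K$ has vertices $aH$, $a^+$ and $a^-$ for $a\in K$. There are edges of length $\pi/6$ from $a^\pm$ to $aH$, and edges of length $\pi/3$ from $a^-$ to $(ay_i)^+$. Consider a cycle with $d$ edges of the second kind; necessarily $d\ge1$. Two successive such edges either share a vertex or are joined through a coset by a path of length $\pi/3$. If the first case occurs $b$ times, the cycle has length $(2d-b)\pi/3$.

The cycle yields a relation $y_{i_1}^{e_1}h_1\cdots y_{i_d}^{e_d}h_d=1$ with $h_j\in H$ and no cancelling pair $y_i^ey_i^{-e}$. At a shared vertex the element $h_j$ is trivial, the signs are opposite, and the indices differ. Now $d=1$ is impossible, and (i) excludes $d=2$. If $d=3$ then $b=0$ by (ii). If $d=4$ then $b\le2$ by (iii). If $d=5$ then $b\le4$, since signs cannot alternate around an odd cycle. So in every case $2d-b\ge6$.

The complex of groups is thus nonpositively curved. It is developable and its development is CAT(0) \cite[II.5.6 and III.$\mathcal C$.4.17]{BH}. Elements of finite order have fixed points, so $M$ is torsion-free. An element fixing the vertices $K$ and $L$ fixes the edge between them, so $K\cap L=H$. A nontrivial element fixing two vertices of type $K$ fixes the geodesic between them. This geodesic uses only edges from $K$-vertices to $L$-vertices, so the element fixes two edges at an $L$-vertex. That contradicts the malnormality of $H$ in $L$.
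\end{proof}

\begin{proof}[Proof of Theorem \ref{six}]
\emph{Existence.} We follow the bookkeeping of \cite{Sh}. List the subsets of $\lambda^+$ of cardinality $\lambda$ as $Y_\xi$, $\xi<\lambda^+$. We build a strictly increasing continuous chain of torsion-free groups $G_\beta$, $\beta<\lambda^+$, with $G_0=1$. Each is a subset of $\lambda^+$ of cardinality at most $\lambda$, and is malnormal in the next.

Suppose $G_\beta$ is given. A \emph{task} is a triple $(w,Y,g)$ in which $w$ is a word in $G_\beta$ and a new letter $t^{\pm1}$, $g\in G_\beta$, and $Y=Y_\xi\subseteq G_\beta$ for some $\xi<\beta$. We require the elements of $Y$ to have distinct levels, all above that of $g$. If there are no tasks, let $G_{\beta+1}=G_\beta*\langle t\rangle$. Otherwise list them in order type $\lambda$.

Call $H\le G_\beta$ \emph{saturated} if, whenever $p,q\in H$ have level $\gamma\ge0$ and $q=apb$ with $a,b\in G_\gamma$, we have $a,b\in H$. By (M1), every subset $S$ lies in a saturated subgroup of cardinality at most $|S|+\aleph_0$. Call a level \emph{new} for $H$ if no element of $H$ has it. For saturated $H$ we have the following.
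\begin{quote}
$(*)$ If $p,q$ have new levels and $q=hph'$ with $h,h'\in H$, then $p$ and $q$ have the same level $\alpha$, and $h,h'\in G_\alpha$.
\end{quote}
Indeed, let $\alpha$ be the larger of the two levels. If $h$ or $h'$ had level above $\alpha$, the equation $h'^{-1}=q^{-1}hp$ and saturation would give $p,q\in H$. As $\alpha$ is new, $h,h'\in G_\alpha$, and $(*)$ follows.

We construct continuous chains $H_i\le L_i$, $i<\lambda$, of torsion-free groups. Here $H_i\le G_\beta$ is saturated, has cardinality at most $|i|+\aleph_0$, and is malnormal in $L_i$; also $L_i\cap H_{i+1}=H_i$. Start with $H_0=1$ and $L_0=\langle t\rangle$.

To treat the $i$th task $(w,Y,g)$, enlarge $H_i$ to a saturated $H$, within the same bound, containing $g$ and the letters of $w$ other than $t^{\pm1}$. Then $H$ is malnormal in $L=H*_{H_i}L_i$. Let $x\in L$ be the value of $w$. If $x\in H$, put $H_{i+1}=H$ and $L_{i+1}=L$. Otherwise choose distinct $a_1,a_2,a_3\in Y$ of new levels, and set $y_1=a_1$, $y_2=a_2$, $y_3=a_3g^{-1}$. These have three distinct new levels. We verify the hypotheses of Lemma \ref{hexagon}.

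If an element as in (i) lies in $H$, then $(*)$ gives $i=j$ and puts $h$ and that element below the level of $y_i$. Now (M3) and malnormality give $e'=-e$ and $h=1$.

If an element as in (ii) lies in $H$, then $(*)$ gives $y_i^ey_j^{-e}=h_1y_l^{\pm1}h_2$, where $y_l$ is the higher of $y_i,y_j$ and $h_1,h_2\in H$ are lower than $y_l$. If $y_l$ has the same sign on both sides, (M1) puts the lower of $y_i,y_j$ in $H$. If the signs differ, (M3) is contradicted.

In (iii) the highest letter occurs once, or twice with the same sign, or at both ends around a nontrivial lower element. In each case the product has the level of that letter, which is new.

Let $H_{i+1}$ be a saturated subgroup containing $H,y_1,y_2,y_3$ and obeying the bound. Let $L_{i+1}$ be the group $M$ of Lemma \ref{hexagon}, with $K=H_{i+1}$. In it $xa_1xa_2xa_3=g$. Finally $\bigcup_iH_i=G_\beta$, and we put $G_{\beta+1}=\bigcup_iL_i$.

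Let $X\subseteq G=\bigcup_\beta G_\beta$ have cardinality $\lambda^+$, and let $g\in G$. Choose $Y_\xi\subseteq X$ whose elements have distinct levels above that of $g$. Choose $x\in X$ of level $\beta>\xi$ with $Y_\xi\subseteq G_\beta$. Then $x$ is the value of some word $w$, and the task $(w,Y_\xi,g)$ ensures that $g\in X^6$.

\emph{Nonexistence.} Suppose $G$ is $5$-Shelah of infinite regular cardinality $\kappa$. Then $\kappa$ is uncountable, by (b)$\Rightarrow$(a) and Ramsey's theorem. No uncountable abelian group is J\'onsson, so $G$ is perfect and its centre has cardinality less than $\kappa$. Passing to the central quotient, we may assume by Gr\"un's lemma that $G$ has trivial centre. Centralizers of nontrivial elements then have cardinality less than $\kappa$. By regularity $G$ is the union of a continuous chain of malnormal subgroups of cardinality less than $\kappa$, starting from $1$.

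Fix $g\ne1$, and a set $X$ of cardinality $\kappa$ whose elements have distinct levels above that of $g$. Consider a positive word in $X$ of length at most $5$ which represents $g$. Delete subwords representing $1$ until none remain, and let $x$ be the highest remaining letter. It occurs at least twice, and by (M2) it is not the only letter.

If $x$ occurs exactly twice, the word is $axbxc$. Then $(xb)^2=1$ by (M3), so $b$ is nonempty. The equation $bxb=x^{-1}$ determines the value of $b$ from $x$, by (M1). If $x$ occurs at least three times, the word is $x^pbx^q$ or $x^pbx^qb'x^r$, where $b,b'$ are nonempty words in lower letters, and $q\ge1$ in the second form. Here the value of $b$ is determined by $x$ and the exponents, by (M1) and (M2).

In every case $b$ is a nonempty subword of length at most $3$ whose value lies in a finite set depending only on $x$. The level of $b$ is the level of one of its letters. This is clear from (M2) except when $b=yzy$ with $z$ lower than $y$. In that case (M3) shows that $b$ has the level of $y$ or equals $z^{-1}$.

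So there are finite sets $F(x)\subseteq X\setminus\{x\}$ such that every word of the above kind contains some $x$ together with a member of $F(x)$. By the free set theorem \cite{EHMR} there is $X'\subseteq X$ of cardinality $\kappa$ with $F(x)\cap X'=\emptyset$ for all $x\in X'$. Then $g\notin(X')^5$, a contradiction.
\end{proof}

\end{document}
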